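\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{GPthm}{Gieseker-Petri Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
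\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\an}{\mathrm{an}}

\begin{document}
\title[A Gieseker-Petri theorem in rank two]{Balanced nilpotent tuples and a Gieseker-Petri theorem in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for a general curve $C$ and a general line bundle $L$, the Petri map of every semistable rank two bundle with determinant $L$ is injective. The corresponding Brill-Noether loci are therefore modeled on generic determinantal varieties at each of their points. The proof follows a hypothetical element of the kernel along a chain of elliptic curves, and controls its leading terms by a valuation constructed one component at a time.
\end{abstract}

\maketitle

\section{Introduction}

Brill-Noether theory in rank two concerns the schemes $B^k(L)$ of stable rank two bundles with determinant $L$ and at least $k$ independent sections, on a smooth complex projective curve $C$ of genus $g \geq 2$. If $L$ has degree $d$ and $k > \max\{0, d-2g+2\}$, the expected dimension of $B^k(L)$ is
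\[
\rho = 3g-3-k(k-d+2g-2).
\]
In rank one, the local structure of Brill-Noether loci is governed by the following result. We write $K$ for the canonical bundle.

\begin{GPthm} \cite{Gie82}
If $C$ is general, then multiplication $H^0(A) \otimes H^0(K \otimes A^{-1}) \to H^0(K)$ is injective for every line bundle $A$.
\end{GPthm}

\noindent In rank two, the tangent space to $B^k(L)$ at a bundle $E$ with $h^0(E) = k$ is the annihilator of the image of the \emph{Petri map}
\[
\mu_E : H^0(E) \otimes H^0(K \otimes E^*) \to H^0(K \otimes \End_0 E),
\]
which is multiplication followed by projection to the traceless part. Thus $B^k(L)$ is smooth of dimension $\rho$ at $E$ exactly when $\mu_E$ is injective.

The literal analogue of the Gieseker-Petri Theorem is false. Bertram, Feinberg, and Mukai observed that the canonical determinant forces excess dimension \cite{BF98, Muk01}, and Osserman found the same behavior for many other determinants \cite{Oss13}. Deciding when the Petri map of a stable bundle is injective has remained a basic open problem, even in rank two; see the survey \cite{GT09}. The closest positive results are the following. Teixidor i Bigas proved injectivity of the symmetrized Petri map for canonical determinant \cite{Tei08}. For general determinant, she constructed one component of $B^k(L)$ of dimension $\rho$ in a range of cases, for instance when $k$ is even and $\rho \geq g-3$ \cite{Tei10}. For varying determinant, Castorena, L\'opez Mart\'in, and Teixidor i Bigas proved injectivity at the general points of certain components \cite{CLT12}.

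Our main result is that, once the determinant is general, the Petri map is injective at every point, with no condition on the genus, the degree, or the number of sections.

\begin{theorem} \label{Thm:Main}
Let $C$ be a general curve of genus $g \geq 2$, and let $L$ be a general line bundle of degree $d$ on $C$. Then $\mu_E$ is injective for every semistable rank two bundle $E$ with determinant $L$.
\end{theorem}

\noindent Because no bundle is excluded, the theorem determines all singularities of these Brill-Noether loci.

\begin{corollary} \label{Cor:Local}
Let $(C,L)$ be general, and let $k > \max\{0, d-2g+2\}$.
\begin{enumerate}
\item At each point $E$, the scheme $B^k(L)$ is \'etale locally the product of an affine space and the variety of $h^1(E) \times h^0(E)$ matrices with kernel of dimension at least $k$.
\item The singular locus of $B^k(L)$ is exactly $B^{k+1}(L)$. If $B^k(L)$ is nonempty, it is normal and Cohen-Macaulay of pure dimension $\rho$, with rational singularities.
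\item The scheme of pairs $(E,V)$, with $E \in B^k(L)$ and $V \subset H^0(E)$ of dimension $k$, is smooth.
\end{enumerate}
\end{corollary}

We prove a stronger statement, which allows vanishing conditions at two points. For the two-pointed theorem in rank one, see \cite{COP19}.

\begin{theorem} \label{Thm:Pointed}
Fix $g \geq 2$, $d$, and $R \geq 0$. Let $(C,p,q,L)$ be a general two-pointed curve of genus $g$ with a line bundle of degree $d$. For every semistable rank two bundle $E$ with determinant $L$, the multiplication map
\[
\sum_{|m|,|m'| \leq R} H^0\big(E(-mp-m'q)\big) \otimes H^0\big(K \otimes E^*(mp+m'q)\big) \to H^0(K \otimes \End_0 E)
\]
is injective. The sum is taken in $H^0(E(Rp+Rq)) \otimes H^0(K \otimes E^*(Rp+Rq))$.
\end{theorem}

\noindent Theorem~\ref{Thm:Main} is the case $R = 0$.

\begin{remark}
Let $g \geq 4$, and let $A$ be a line bundle of degree $g-1$ with $h^0(A) \geq 2$. The Petri map of $A \oplus (K \otimes A^{-1})$ kills $\wedge^2 H^0(A)$, so some hypothesis on the determinant is needed. Adding general line bundles of degree $g-1$ as summands shows that Theorem~\ref{Thm:Main} fails in every rank greater than two. We do not address special determinants, or the question of when $B^k(L)$ is nonempty.
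\end{remark}

We now outline the proof. As in \cite{EH83, Wel85, Tei08}, we degenerate the curve and follow the order of vanishing of an element of the kernel from node to node. Our special fiber is a chain of elliptic curves. In rank two the order alone gives no contradiction, because it can stay at a borderline value along an arbitrarily long subchain. At each node of such a subchain, the leading term of the kernel element is a tuple of nilpotent $2 \times 2$ matrices with sum zero. Crossing an elliptic curve on which the bundle has even degree conjugates these matrices by different members of a pencil.

We call a tuple \emph{balanced} if the matrices with any one given kernel already sum to zero. The main point is that the tuples at the nodes are \emph{tropically balanced}: for a suitable valuation, their leading parts are balanced in every basis. This is a matrix form of the tropical dependence of Jensen and Payne \cite{JP14}, in which a minimum valuation must be attained twice. The valuation is refined at each elliptic curve by letting that curve degenerate to a Tate curve. The delicate step is to choose this degeneration, by an intermediate value argument, so that one singular member of the pencil moves out of the way (Lemma~\ref{Lem:Tate}). The last curve of the subchain is not degenerated, and it cannot support a nonzero tropically balanced tuple.

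Sections~\ref{Sec:Balanced} and \ref{Sec:Transfer} contain the linear algebra over valued fields. Section~\ref{Sec:Elliptic} relates it to bundles on an elliptic curve, and Section~\ref{Sec:Chain} constructs the limits on a chain. The theorems are proved in Section~\ref{Sec:Proof}.

\section{Balanced tuples} \label{Sec:Balanced}

In this section and the next, $\Omega$ and its subfields $F$, $F'$ are algebraically closed of characteristic zero. Valuations may have any rank, are written multiplicatively, and are trivial on $\QQ$. A bar denotes reduction, and $\| \cdot \|$ denotes the largest absolute value of an entry of a matrix or tuple of matrices.

Let $V$ be a two-dimensional vector space over $\Omega$. The \emph{direction} of a nonzero nilpotent endomorphism of $V$ is its kernel, which is also its image. Given a basis, we write $z$ for the line through $(z,1)$ and $\infty$ for the line through $(1,0)$. The nilpotents with direction $z$ are the nonzero multiples of
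\[
N(z) = \begin{pmatrix} z & -z^2 \\ 1 & -z \end{pmatrix},
\]
and we have
\begin{equation} \label{Eq:Conj}
\begin{pmatrix} \gamma & h \\ 0 & 1 \end{pmatrix} N(w) \begin{pmatrix} \gamma & h \\ 0 & 1 \end{pmatrix}^{-1} = \gamma^{-1} N(\gamma w + h).
\end{equation}

\begin{definition}
A \emph{null tuple} is a family $\nu = (\nu_n)_{n \in \ZZ}$ of nilpotent endomorphisms of $V$, almost all zero, with $\sum \nu_n = 0$. A \emph{class} of $\nu$ is the set of indices of the nonzero $\nu_n$ with a given direction. The tuple is \emph{balanced} if the sum over each class is zero.
\end{definition}

\begin{lemma} \label{Lem:Three}
A null tuple in which at most three classes have nonzero sum is balanced.
\end{lemma}

\begin{proof}
The nilpotents form the cone over a smooth conic, so any three with distinct directions are linearly independent.
\end{proof}

Suppose $\Omega$ is valued. A \emph{reduction} of a nonzero null tuple $\nu$ is obtained by choosing a basis of $V$, multiplying all $\nu_n$ by one scalar so that $\|\nu\| = 1$, and passing to the residue field. It is a nonzero null tuple. The reduction of the zero tuple is zero. Every reduction of a balanced tuple is balanced.

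\begin{definition}
A null tuple over $\Omega$ is \emph{tropically balanced over} a subfield $F$ if there is a valuation on $\Omega$, trivial on $F$, for which all of its reductions are balanced.
\end{definition}

\noindent This property is unchanged by scaling, conjugation, and reindexing. Balanced tuples have it, by the trivial valuation.

\begin{lemma} \label{Lem:Directions}
Let $\nu$ be a null tuple, and suppose that in some basis each nonzero $\nu_n$ has direction $x_n \in \Omega$.
\begin{enumerate}
\item If $\Omega$ is valued and the $|x_n|$ are distinct, then every reduction of $\nu$ is balanced.
\item If the $x_n$ are distinct elements of $F$ and $\nu$ is tropically balanced over $F$, then $\nu = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|z_1| < \cdots < |z_4|$, the cross ratio $(z_1-z_2)(z_3-z_4)/((z_1-z_3)(z_2-z_4))$ has absolute value less than one. Four points with distinct reductions in some basis have unit cross ratio. So in (1), every reduction has at most three classes, and Lemma~\ref{Lem:Three} applies. In (2), every class of the reduction in the given basis has a single element, so this reduction is balanced only if it is zero.
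\end{proof}

\section{Transfer along a pencil} \label{Sec:Transfer}

Let $J$ be an elliptic curve over $\Omega$, with points $\delta$ and $\lambda$. The triple $(J,\delta,\lambda)$ is \emph{generic over} $F$ if its moduli generate a field of transcendence degree three over $F$. All triples in this section are generic over $\overline{\QQ}$. We use Weierstrass coordinates in which $y^2$ is a cubic polynomial in $x$, and set
\[
u_n = \lambda + n\delta, \qquad x_n = x(u_n).
\]
The $x_n$ are finite and distinct.

\subsection{Transfers}

Let $a \in J(\Omega)$, and put $b = a - \delta$.

\begin{definition} \label{Def:Transfer}
A null tuple $\nu'$ on $V'$ is an \emph{$a$-transfer} of a null tuple $\nu$ on $V$ if there is a pencil $T(x) = T_0 + xT_1$ of linear maps $V \to V'$ with the following properties.
\begin{enumerate}
\item[(T1)] The determinant of $T$ is nonzero, and its roots, as a quadratic on $\PP^1$, are $x(a)$ and $x(b)$.
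\item[(T2)] $T(x_n)\, \nu_n = \nu'_n\, T(x_n)$ for all $n$.
\item[(T3)] If $x(a)$ and $x(b)$ are finite, distinct, and different from all $x_n$, then
\[
\sum_n c_n \left( \frac{y(a)}{x_n - x(a)} - \frac{y(b)}{x_n - x(b)} \right) = 0,
\]
where $c_n, -c_n$ are the diagonal entries of $\nu_n$ with respect to the decomposition $V = \ker T(x(a)) \oplus \ker T(x(b))$.
\end{enumerate}
\end{definition}

\noindent These conditions are symmetric in $a$ and $b$, and do not depend on the Weierstrass coordinates. We put $T(\infty) = T_1$. If the two roots are distinct, then $T$ has rank one at each of them, with distinct kernels and distinct images, by (T1). We call $n$ a \emph{root index} if $x_n$ is a root.

\begin{lemma} \label{Lem:Roots}
Assume \textup{(T1)} and \textup{(T2)}. At a root index, $T(x_n)$ has rank one, $\nu_n$ is zero or has direction $\ker T(x_n)$, and $\nu'_n$ is zero or has direction $\operatorname{im} T(x_n)$. Moreover, $\nu = 0$ if and only if $\nu' = 0$.
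\end{lemma}

\begin{proof}
If $x_n = x(a) = x(b)$, then $2u_n = \pm\delta$, contrary to genericity. So $x_n$ is a simple root, and $T(x_n)$ has rank one. By (T2), the nilpotent $\nu_n$ preserves the kernel of $T(x_n)$, and $\nu'_n$ preserves its image. If one tuple is zero, then the other has at most two nonzero entries, with distinct directions. Their sum is zero, so they vanish.
\end{proof}

The rest of this section proves the following proposition.

\begin{proposition} \label{Prop:Transfer}
Let $F \subset F' \subset \CC$ be countable algebraically closed fields, and let $(J,\delta,\lambda)$ be defined over $F'$ and generic over $F$. Let $a \in J(\CC)$, and let $\nu'$ be an $a$-transfer of $\nu$. If $\nu$ is tropically balanced over $F'$, then $\nu'$ is tropically balanced over $F$.
\end{proposition}

\subsection{Reduction with the curve held fixed}

\begin{lemma} \label{Lem:Constant}
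Suppose $\Omega$ has a valuation that is trivial on a field of definition $F'$ of $(J,\delta,\lambda)$. Let $\nu'$ be an $a$-transfer of $\nu$, and suppose all reductions of $\nu$ are balanced. Then each reduction of $\nu'$ is either balanced or an $\bar a$-transfer of a reduction of $\nu$.
\end{lemma}

\begin{proof}
Take Weierstrass coordinates over $F'$. We may assume that $\nu$ and $\nu'$ are nonzero. Fix a basis of $V'$. By (T1), the map $(T_0,T_1) : V \to V' \oplus V'$ is injective. Choose a basis for the preimage of the lattice of integral vectors. Then $T_0$ and $T_1$ are integral, and $\bar T_0$ and $\bar T_1$ have no common kernel. Scale $\nu$ and $\nu'$ together so that $\|\nu\| = 1$.

Suppose first that $\det \bar T = 0$. Then all $\bar T(x)$ have rank one, with a common image $P$ and pairwise distinct kernels. Since $\bar\nu$ is nonzero and balanced, two of its entries have the same direction. For one of them, say $\bar\nu_n$, this direction is not $\ker \bar T(x_n)$. Hence
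\[
\det T(x_n) \cdot \nu'_n = T(x_n)\, \nu_n \operatorname{adj} T(x_n)
\]
has nonzero reduction, and $\|\nu'\| > 1$. If $\bar\nu'$ is the reduction after rescaling, then (T2) gives $\bar\nu'_m \bar T(x_m) = 0$ for all $m$. So every nonzero entry of $\bar\nu'$ has direction $P$, and $\bar\nu'$ is balanced.

Now suppose $\det \bar T \neq 0$, so that $\bar T$ satisfies (T1) for $\bar a$. If $\|\nu'\| \neq 1$, then rescaling and reducing (T2) relates a nonzero null tuple to the zero tuple, contradicting Lemma~\ref{Lem:Roots}. Hence $\|\nu'\| = 1$ and (T2) reduces. If the hypothesis of (T3) holds for $\bar a$, then it holds for $a$, all denominators are units, and the two kernels have distinct reductions. So (T3) reduces as well.
\end{proof}

\subsection{Choosing a degeneration of the curve}

The next lemma produces a valuation for which the $|x_n|$ are distinct and one root is larger than nearly all of them. The valuation depends on $a$. We regard $|\infty|$ as larger than all other absolute values.

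\begin{lemma} \label{Lem:Tate}
Let $(J,\delta,\lambda)$ be generic over a countable field $F \subset \Omega$, let $a \in J(\Omega)$, and let $I \subset \ZZ$ be finite and nonempty. There are an algebraically closed valued extension $\Omega'$ of $\Omega$, trivially valued on $F$, and Weierstrass coordinates over $\Omega'$ such that the following hold, after possibly interchanging $a$ and $b$.
\begin{enumerate}
\item The $|x_n|$, for $n \in \ZZ$, are nonzero and distinct.
\item Either
\begin{enumerate}
\item[(i)] $|x(a)| > |x_n|$ and $|x(b)| > |x_n|$ for all $n \in I$, or
\item[(ii)] $|x(a)| > |x(b)|$, and $|x(a)| > |x_n|$ for all but at most one $n \in I$.
\end{enumerate}
\item If $|x(b)| = |x_m| = |x(b) - x_m|$ for some $m$, then for $u \in \{a,b\}$ and all $n \in \ZZ$,
\[
0 < |y(u)| = |x(u)| < |\infty| \quad \mbox{and} \quad |x_n - x(u)| = \max\{|x_n|, |x(u)|\}.
\]
\end{enumerate}
\end{lemma}

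\begin{proof}
Let $\KK = F((Q^{\RR}))$ be the field of Hahn series, with additive valuation $\val$. It is complete and algebraically closed, of infinite transcendence degree over $F$. On the Tate curve $\mathbb{G}_m/Q^{\ZZ}$ we use the Weierstrass coordinates
\[
x(z) = \sum_{j \in \ZZ} \frac{Q^j z}{(1-Q^j z)^2}, \qquad y(z) = z\, x'(z);
\]
see \cite[Chapter~V]{Sil94}. For a point $u$ over a complete extension of $\KK$, represented by $z$, let $\trop(u) \in \RR/\ZZ$ be the class of $\val(z)$, and let $\langle u \rangle \in [0,\frac12]$ be its distance from $0$. If $0 < \val(z) < \frac12$, the series show that
\begin{equation} \label{Eq:Tate}
x(z)/z \quad \mbox{and} \quad y(z)/z \quad \mbox{both reduce to } 1.
\end{equation}
Also, $\val x(u) \leq 0$ if $\langle u \rangle = 0$, and $\val x(u) \geq \frac12$ if $\langle u \rangle = \frac12$. In particular, $\langle u \rangle < \langle u' \rangle$ implies $|x(u)| > |x(u')|$.

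Choose an algebraically closed field $F_1 \subset \Omega$, of finite transcendence degree over $F$, such that $(J,\lambda)$ is defined over $F_1$, the point $\delta$ is not, and $a$ is algebraic over $F_1(\delta)$. For this, adjoin to $F$ the moduli of $(J,\lambda)$, and also adjoin $a$ if it is transcendental over $F$ and the moduli of the triple. Fix an irrational number $\ell \in (0,\frac12)$. The $j$-invariant of the Tate curve and $x(Q^\ell)$ have valuations $-1$ and $\ell$, so they are algebraically independent over $F$. The Tate curve with the point $Q^\ell$ is thus a generic pair over $F$, and there is an $F$-embedding $F_1 \subset \KK$ that identifies $(J,\lambda)$ with this pair.

The point $(\delta,a)$ is the generic point of a curve in $J \times J$ over $F_1$. Let $Z$ be its normalization. We view $\delta$ and $a$ as morphisms $Z_\KK \to J_\KK$, the first of which is finite. A finite morphism of curves restricts to a finite harmonic morphism of suitable Berkovich skeletons \cite{ABBR15}, and edges lift along such a morphism from any starting point. So the path $[0,1] \to \RR/\ZZ$ around the skeleton of $J_\KK^\an$ lifts through $\delta$ to a path in $Z_\KK^\an$. This gives valuations on $\KK(Z)$, indexed by $s \in [0,1]$, for which
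\[
\trop(\delta) = s, \qquad \trop(u_n) = \ell + ns, \qquad \trop(a) = \alpha(s), \qquad \trop(b) = \alpha(s) - s,
\]
where $\alpha : [0,1] \to \RR$ is continuous.

The interval $[\alpha(s)-s, \alpha(s)]$ contains an integer when $s = 1$. At the smallest value $s_0$ for which it contains an integer, one of its endpoints is an integer. Interchanging $a$ and $b$ if necessary, we have $\langle a \rangle = 0$ at $s_0$. If $s_0$ is $0$ or $1$, then also $\langle b \rangle = 0$, while $\langle u_n \rangle = \ell$ for all $n$. Otherwise $\langle b \rangle > 0$, and $\langle u_n \rangle = 0$ for at most one $n$, because $\ell$ is irrational.

Now take $s$ close to $s_0$, with $1, \ell, s$ linearly independent over $\QQ$. Then (2) holds by continuity. The numbers $\langle u_n \rangle$ are distinct and lie in $(0,\frac12)$, which gives (1). Under the hypothesis of (3), it follows from \eqref{Eq:Tate} that $b = \pm u_m + \tau$, where $\tau$ is represented by a unit whose residue is not $1$. Then $a = \pm u_{m'} + \tau$, with $|m'-m| = 1$. Now (3) follows from \eqref{Eq:Tate} and (1). Finally, let $\Omega'$ be an algebraically closed field containing $\Omega$ and $\KK(Z)$ over $F_1(Z)$, and extend the valuation to it.
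\end{proof}

\subsection{Reduction along the degeneration}

\begin{lemma} \label{Lem:Lacunary}
Let $\Omega'$ be as in Lemma~\ref{Lem:Tate}. Let $\nu'$ be an $a$-transfer of a balanced tuple $\nu$, with both tuples supported in $I$. Then every reduction of $\nu'$ over $\Omega'$ is balanced.
\end{lemma}

\begin{proof}
We may assume $\nu' \neq 0$. Fix a basis of $V'$, and scale so that $\|\nu'\| = 1$. Introduce a coordinate $X$ on $\PP^1$ by
\[
1/X = 1/x - 1/x(a).
\]
Write $X_n$ for the image of $x_n$ and $r$ for the image of $x(b)$. The other root is now $\infty$. The coordinate change restricts to an isometry of the open disc $|x| < |x(a)|$ onto itself, fixing $0$. By Lemma~\ref{Lem:Tate}(1) and (2), the $|X_n|$ for $n \in I$ are distinct. In particular,
\begin{equation} \label{Eq:Max}
|X_m - X_n| = \max\{|X_m|, |X_n|\}
\end{equation}
for distinct $m, n \in I$ that are not root indices.

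Rescaling the members of the pencil, write it as $T_0 + XT_1$, where $T_1$ is now singular. If $T_1 = 0$, then $\nu'$ is conjugate to $\nu$ and we are done. Otherwise, after an integral change of basis of $V'$, the image of $T_1$ is the line $\infty$. The second row of $T$ is then constant. In a suitable basis of $V$,
\[
T = \begin{pmatrix} 1 & \gamma X \\ 0 & 1 \end{pmatrix} \ \mbox{ if } r = \infty, \qquad
T = \begin{pmatrix} X - r & h \\ 0 & 1 \end{pmatrix} \ \mbox{ if } r \neq \infty.
\]
Call a class of $\nu$ \emph{ordinary} if its direction $w$ is finite and, when $r \neq \infty$, nonzero. By Lemma~\ref{Lem:Roots}, ordinary classes contain no root indices, and a nonzero $\nu'_n$ with $n$ in no ordinary class has direction $\infty$ or, when $r \neq \infty$, direction $h$. For $n$ in an ordinary class $\Gamma$, write
\[
\nu'_n = \beta_n N(z_n).
\]
Note that $|\beta_n| \leq 1$ and $|\beta_n z_n| \leq 1$. The reduction $\bar\nu'_n$ is nonzero with finite direction if and only if $\bar\beta_n \neq 0$, and then $|z_n| \leq 1$.

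\medskip
\noindent \emph{Case 1: $r = \infty$, or $r \neq \infty$ and $|h| > 1$.}
Only ordinary classes contribute to the finite directions of $\bar\nu'$. We claim that each ordinary class $\Gamma$ satisfies
\begin{equation} \label{Eq:ClassSum}
\sum_{n \in \Gamma} \bar\beta_n = 0,
\end{equation}
and that, for a nonzero constant $\gamma$ independent of $\Gamma$,
\begin{equation} \label{Eq:Scale}
|z_m - z_n| = |\gamma| \max\{|X_m|, |X_n|\}
\end{equation}
whenever $m \neq n$ are in $\Gamma$ and $\bar\beta_m \bar\beta_n \neq 0$.

If $r = \infty$, then \eqref{Eq:Conj} gives $z_n = w + \gamma X_n$ and $\sum_\Gamma \beta_n = 0$, since $\nu$ is balanced. Both claims follow. If $r \neq \infty$, then \eqref{Eq:Conj} gives
\[
z_n = h + w(X_n - r) \quad \mbox{and} \quad \sum_{n \in \Gamma} \beta_n (z_n - h) = 0.
\]
Dividing the sum by $h$ and reducing proves \eqref{Eq:ClassSum}. For $m$ and $n$ as in \eqref{Eq:Scale}, we have $|w(X_n - r)| = |h| > 1$, while $|wX_n| \leq |z_m - z_n| \leq 1$ by \eqref{Eq:Max}. Hence $|wr| = |h|$. So if such a pair exists, then $r \neq 0$ and \eqref{Eq:Scale} holds with $\gamma = h/r$.

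At most one index $n_* \in I$ has $|\gamma X_{n_*}| = 1$. By \eqref{Eq:Scale}, all indices $n \neq n_*$ in $\Gamma$ with $\bar\beta_n \neq 0$ have the same $\bar z_n$. By \eqref{Eq:ClassSum}, a class not containing $n_*$ contributes zero to each finite direction of $\bar\nu'$. The class containing $n_*$, if any, contributes to at most two finite directions. Counting $\infty$, at most three classes of $\bar\nu'$ have nonzero sum, and Lemma~\ref{Lem:Three} applies.

\medskip
\noindent \emph{Case 2: $r \neq \infty$ and $|h| \leq 1$.}
After another integral change of basis of $V'$, we have $h = 0$. Then $\nu_n$ and $\nu'_n$ have the same upper left entry $c_n$, which is, up to an overall sign, the coefficient in (T3). We have $|c_n| \leq 1$, with equality exactly when $\bar\nu'_n$ is nonzero with direction different from $0$ and $\infty$. On each ordinary class, $\sum_\Gamma c_n = 0$ and $z_n = w(X_n - r)$.

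Suppose $\bar c_n \neq 0$. Then $\bar c_{n'} \neq 0$ for another index $n'$ in the same class, and
\[
|X_n - r| = |X_{n'} - r| = |w|^{-1}.
\]
Since $|X_n| \neq |X_{n'}|$, this forces $|X_n| \leq |r|$ and $|X_n - r| = |r|$. If $|X_n| < |r|$ for every $n$ with $\bar c_n \neq 0$, then $\bar z_n$ is constant on the set of such indices in each class. In that event only the directions $0$ and $\infty$ of $\bar\nu'$ can have nonzero sum, and we are done.

It remains to exclude an index $m$ with $\bar c_m \neq 0$ and $|X_m| = |r| = |X_m - r|$. In alternative (i) of Lemma~\ref{Lem:Tate}(2) we have $|r| > |X_m|$, so we are in alternative (ii). Then $|x_m| = |x(b)| = |x_m - x(b)| < |x(a)|$, and every other index $n$ with $\bar c_n \neq 0$ has $|x_n| < |x(b)|$. By Lemma~\ref{Lem:Tate}(3), the hypothesis of (T3) holds. Since $\sum c_n = 0$, we can write (T3) as
\[
\sum_n c_n \big( \phi_a(x_n) - \phi_b(x_n) \big) = 0, \qquad \mbox{where} \quad \phi_u(x) = \frac{y(u)}{x(u)} \cdot \frac{x}{x - x(u)}.
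\]
Again by Lemma~\ref{Lem:Tate}(3), we have $|\phi_u(x_n)| = \min\{1, |x_n/x(u)|\}$ for $u \in \{a,b\}$. So $c_m \phi_b(x_m)$ is a unit, and all other terms have absolute value less than one. This is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Transfer}]
Choose a valuation on $\CC$, trivial on $F'$, for which all reductions of $\nu$ are balanced. Let $\Omega \supset F'$ be its residue field. Apply Lemma~\ref{Lem:Tate} to $\bar a \in J(\Omega)$ and a set $I$ containing the supports of $\nu$ and $\nu'$, and restrict the resulting valuation to $\Omega$. Note that this second valuation does not depend on any choice of basis.

The composite of the two valuations is a valuation on $\CC$ that is trivial on $F$. Any reduction of $\nu'$ for the composite is obtained by reducing for the first valuation and then for the second. By Lemma~\ref{Lem:Constant}, the first step gives a balanced tuple or an $\bar a$-transfer of one. In both cases the second step gives a balanced tuple, in the latter case by Lemma~\ref{Lem:Lacunary}.
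\end{proof}

\section{Tensors on an elliptic curve} \label{Sec:Elliptic}

Let $Y$ be a smooth complex curve of genus one with distinct points $p$ and $q$, and let $U = Y \smallsetminus \{p,q\}$.

\subsection{Orders and symbols} \label{Sec:Symbols}

Let $\cY$ be an orbifold curve obtained from $Y$ by adding cyclic stabilizers, possibly trivial, at $p$ and $q$. Let $\cE$ be a rank two bundle on $\cY$, and set
\[
H = H^0(U,\cE), \qquad H' = H^0(U, K \otimes \cE^*).
\]
The space $H$ is filtered by order of vanishing at $p$, measured in an equivariant coordinate $\xi$ on an orbifold chart. Since $U$ is affine, each graded piece $\gr^m_p H$ is a full eigenspace, possibly zero, for the action of the stabilizer on the fiber $\cE_p$. We say that $p$ is \emph{scalar} if this action is by scalars. In that case the nonzero graded pieces are copies of $\cE_p$. Otherwise, they are one-dimensional.

In an equivariant frame at $p$, a tensor $\kappa \in H \otimes H'$ has an expansion
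\[
\kappa = \sum_{m,m'} c_{m,m'} \; \xi^m \otimes \xi^{m'} \frac{d\xi}{\xi}, \qquad c_{m,m'} \in \End(\cE_p).
\]
Its \emph{order} at $p$ is $o_p(\kappa) = \min \{ m + m' : c_{m,m'} \neq 0 \}$. The same definitions apply at $q$.

We let $s \otimes t$ act on $H$ by
\[
s' \mapsto \Res_p \langle t, s' \rangle \, s = -\Res_q \langle t, s' \rangle \, s.
\]
Up to a nonzero constant, $\kappa$ sends $\sum s_j \xi^j$ to $\sum c_{m,-j} s_j \xi^m$. This formula shows that $\kappa$ is determined by the resulting finite rank operator, and that the operator preserves the filtration at $p$ if and only if $o_p(\kappa) \geq 0$. In this case, the \emph{symbol} $\sigma_p(\kappa)$ is the family of induced endomorphisms of the graded pieces. It is a nonzero multiple of $(c_{m,-m})_m$, and it vanishes exactly when $o_p(\kappa) > 0$. The same holds at $q$.

The \emph{product} of $\kappa$ is its image in $H^0(U, K \otimes \End \cE)$.

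\begin{definition}
A tensor $\kappa$ is \emph{admissible} if its product is a $1$-form times the identity, and its operator is nilpotent and preserves both filtrations.
\end{definition}

\begin{lemma} \label{Lem:Symbols}
If $o_p(\kappa) \geq 0$ and the entries of $\sigma_p(\kappa)$ are nilpotent, then the operator of $\kappa$ is nilpotent. The symbol of an admissible tensor is a null tuple at a scalar point, and is zero at a nonscalar point.
\end{lemma}

\begin{proof}
The image of the operator is a finite-dimensional invariant subspace, whose graded pieces embed in those of $H$. This proves the first statement. A nilpotent operator has nilpotent symbols, and these vanish on one-dimensional graded pieces. The sum $\sum c_{m,-m}$ is the coefficient of $d\xi/\xi$ in the product. For an admissible tensor it is both scalar and traceless, hence zero.
\end{proof}

\subsection{Semistable bundles}

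For the rest of this section, the stabilizers are trivial and $E$ is a semistable rank two bundle on $Y$. Let $J = \Pic^0(Y)$, identified with $Y$ by taking $q$ as origin, and let $\delta = [p-q]$. We assume that
\begin{equation} \label{Eq:Triple}
\big(J, \ \delta, \ \det E \otimes \cO(-(\deg E)\, q)\big)
\end{equation}
is defined over $F'$ and generic over $F$, where $F \subset F' \subset \CC$ are countable and algebraically closed. For each point $\lambda$ that occurs below, $-2\lambda$ differs from the last entry of \eqref{Eq:Triple} by a multiple of $\delta$. Hence $(J,\delta,\lambda)$ is also defined over $F'$ and generic over $F$.

Twisting $E$ by multiples of $p$ and $q$ only reindexes the filtrations, so we may assume that $E$ has degree $0$ or $1$. In degree $0$, it is an extension of a line bundle $B$ by a line bundle $A$, both of degree zero, and the extension splits if $A \neq B$ \cite{Ati57}.

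\begin{lemma} \label{Lem:Vanishing}
An admissible tensor whose two symbols vanish is zero.
\end{lemma}

\begin{proof}
Suppose $\kappa \neq 0$. Write it in terms of bases of finite-dimensional subspaces of $H$ and $H'$, each adapted to both filtrations. Consider a term $s \otimes t$ that occurs, and put $G = E(-\ord_p(s)\, p - \ord_q(s)\, q)$. Then $s \in H^0(G)$. Since both orders of $\kappa$ are positive, $t \in H^0(K \otimes G^*)$.

By semistability $\deg G = 0$. So $\deg E = 0$ and $G = E(-np+nq)$, where $A$ or $B$ equals $n\delta$. Since $A + B \notin \ZZ\delta$, the integer $n$ is unique and $h^0(G) = h^1(G) = 1$. Therefore $\kappa$ is a multiple of $s \otimes t$. Its product has rank one at a general point, so it is not scalar.
\end{proof}

\begin{lemma} \label{Lem:Odd}
Suppose $\deg E$ is odd and $\kappa$ is admissible. Then $\sigma_q(\kappa)$ is tropically balanced over $F$. If $\sigma_p(\kappa)$ is tropically balanced over $F'$, then it is zero.
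\end{lemma}

\begin{proof}
The bundle $E$ is stable of degree one, so each $M \in J$ embeds in $E$, uniquely up to scale, as a subbundle. For $M \neq M'$, the map $M \oplus M' \to E$ drops rank only at the point of the linear system $|\det E - M - M'|$. The fibers of the morphism $J \to \PP(E_p)$ given by $M \mapsto M_p$ are therefore the pairs $\{M, (\det E)(-p) - M\}$. In a suitable basis of $E_p$, this morphism is $M \mapsto x(M + \lambda)$, where $-2\lambda = (\det E)(-p)$.

The operator of $\kappa$ preserves the line $H^0(E(-np+nq))$, and kills it because it is nilpotent. So the entry of $\sigma_p(\kappa)$ on $\gr_p^n H$ is zero or has direction $x_n$. The statement about $\sigma_p(\kappa)$ now follows from Lemma~\ref{Lem:Directions}(2). The same description holds at $q$, with a different $\lambda$, and the statement about $\sigma_q(\kappa)$ follows from Lemmas~\ref{Lem:Tate}(1) and \ref{Lem:Directions}(1).
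\end{proof}

\begin{lemma} \label{Lem:Even}
Suppose $\deg E = 0$ and $\kappa$ is admissible. Let $\nu_n$ and $\nu'_n$ be the entries of its symbols on $\gr_p^n H$ and $\gr_q^{-n-1} H$.
\begin{enumerate}
\item The tuple $\nu'$ is an $a$-transfer of $\nu$, for some $a \in J$.
\item Suppose $\kappa \neq 0$, all nonzero $\nu_n$ have direction $P$, and all nonzero $\nu'_n$ have direction $P'$. Then the degree zero bundle $E' \subset E(q)$ of sections with values in $P$ at $p$ and in $P'$ at $q$ is not semistable.
\end{enumerate}
\end{lemma}

\begin{proof}
The spaces $H_M = H^0(E \otimes M^{-1}(q))$, for $M \in J$, form a rank two bundle on $J$. Evaluation at $p$ and $q$ gives maps $\alpha_M : H_M \to E_p$ and $\beta_M : H_M \to E_q$, up to twists by line bundles on $J$. So
\[
T_M = \beta_M \circ \operatorname{adj}(\alpha_M)
\]
is a section of $\Hom(E_p,E_q)$ tensored with a line bundle on $J$.

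The section of $A \otimes M^{-1}(q)$ vanishes at the point $A - M$, which is $q$ when $M = A$ and is $p$ when $M = A - \delta$. The same holds for $B$. Thus $T_M$ is triangular with respect to $A \subset E$, and its diagonal entries have divisors $(A) + (B-\delta)$ and $(B) + (A-\delta)$. Choose $\lambda$ with $2\lambda = \delta - A - B$, and put
\[
u = M + \lambda, \qquad a = A + \lambda, \qquad b = a - \delta.
\]
In the variable $u$, the two divisors are $(a) + (-a)$ and $(b) + (-b)$. Hence $T_M$ is a pencil in $x(u)$ that satisfies (T1).

For $M = n\delta$, the space $H_M$ is $H_n = H^0(E(-np+(n+1)q))$. It is preserved by $\kappa$, which restricts to a nilpotent $k_n$ with $\alpha_M k_n = \nu_n \alpha_M$ and $\beta_M k_n = \nu'_n \beta_M$. The adjugate of a traceless $2 \times 2$ matrix is its negative, so the first equation gives $k_n \operatorname{adj}(\alpha_M) = \operatorname{adj}(\alpha_M) \nu_n$. This proves (T2).

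Under the hypothesis of (T3), we have $E = A \oplus B$, with $A, B \notin \ZZ\delta$, and the two kernels are $A_p$ and $B_p$. The maps $\alpha_{n\delta}$ are isomorphisms, so $H = \bigoplus H_n$ by Riemann-Roch. Let $s_n^A, s_n^B$ be a basis of $H_n$ compatible with the splitting. Let $t_n^A$ span $H^0(K \otimes A^{-1}((n+1)p - nq))$, normalized so that $s_n^A t_n^A$ has residue $1$ at $p$, and define $t_n^B$ in the same way. For $m \neq n$, the form $s_m^A t_n^A$ is regular at $p$ or at $q$. So these elements of $H'$ are dual to our basis of $H$, and the diagonal part of $\kappa$ is
\[
\sum_n c_n \big( s_n^A \otimes t_n^A - s_n^B \otimes t_n^B \big).
\]
Uniformize $J$, and let $f(z) = \zeta(z-\delta) - \zeta(z)$, where $\zeta$ is the Weierstrass zeta function. The form $s_n^A t_n^A$ has simple poles at $p$ and $q$ and vanishes at $A - n\delta = a - u_n$, so it equals $(f(z) - f(a-u_n))\,dz$. Likewise, $s_n^B t_n^B = (f(z) - f(-b-u_n))\,dz$. The two diagonal entries of the product of $\kappa$ agree, so
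\[
\sum_n c_n = 0 \quad \mbox{and} \quad \sum_n c_n \big( f(a-u_n) + f(-b-u_n) \big) = 0.
\]
The identity $\zeta(u+a) - \zeta(u-a) - 2\zeta(a) = -\wp'(a)/(\wp(u) - \wp(a))$ gives
\[
f(a-u) + f(-b-u) = \frac{\wp'(a)}{\wp(u) - \wp(a)} - \frac{\wp'(b)}{\wp(u) - \wp(b)} + \mbox{constant},
\]
and (T3) follows. This proves (1).

In (2), Lemmas~\ref{Lem:Roots} and \ref{Lem:Vanishing} show that $\nu \neq 0$. So $\nu_n \neq 0$ for at least two indices $n$. For these, (T2) gives $T(x_n)P \subset P'$, and hence $T(x)P \subset P'$ for all $x$. For general $M$ the map $\alpha_M$ is invertible, and $\alpha_M^{-1}(P)$ is a nonzero subspace of $H^0(E' \otimes M^{-1})$. A semistable bundle of degree zero has sections after only finitely many such twists.
\end{proof}

\section{Limits on a chain of elliptic curves} \label{Sec:Chain}

Let $X_0$ be a chain of two-pointed genus one curves $(Y_i,p_i,q_i)$, for $1 \leq i \leq g$, with $q_i$ glued to $p_{i+1}$. Let $L_0$ be a line bundle of degree $d$ on $X_0$, whose restriction $L_i$ to $Y_i$ has degree $d_i$. We choose these data so that the $3g$ moduli of the triples
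\[
\big( \Pic^0(Y_i), \ [p_i - q_i], \ L_i(-d_i q_i) \big)
\]
are algebraically independent over $\QQ$. Let $F_i \subset \CC$ be the algebraic closure of the field generated by the moduli of the triples with index at least $i$, and let $F_{g+1} = \overline{\QQ}$. The $i$th triple is defined over $F_i$ and generic over $F_{i+1}$.

Suppose that Theorem~\ref{Thm:Pointed} is false. By boundedness of semistable bundles, the set of $(C,p,q,L)$ for which its conclusion fails is constructible, so it contains a dense open set. The stack of two-pointed stable curves with a line bundle is smooth. Choose a curve through $(X_0,p_1,q_g,L_0)$ in this stack that meets the open set and is transverse to the divisor along which each node persists. After a finite base change and compactification, we obtain the following.

There is a projective surface $X$, fibered over a smooth projective curve $S$, with fiber $X_0$ over a point $0 \in S$. It has sections $p$ and $q$ through $p_1$ and $q_g$, and a line bundle $\cL$ extending $L_0$. It is smooth except at the nodes of $X_0$, where it has local equation $vw = t^e$. Here $t$ is a uniformizer at $0$, and $e \geq 2$ is the same at all nodes. On the generic fiber there is a geometrically semistable rank two bundle $E$ with determinant $\cL$, and a nonzero element $\kappa$ in the kernel of the map in Theorem~\ref{Thm:Pointed}.

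Let $\cX$ be the smooth orbifold surface with coarse space $X$, whose chart at a node is given by $v = \xi^e$, $w = \eta^e$, and $t = \xi\eta$. Its special fiber is a twisted curve in the sense of \cite{AV02}, with components $\cY_i$. We use rational intersection numbers on $\cX$ \cite{Vis89}. We have $\cY_i \cdot \cY_{i+1} = 1/e$. Hence $\cY_i^2 = -2/e$ for $1 < i < g$, and $\cY_1^2 = \cY_g^2 = -1/e$.

\subsection{Extending the bundle}

For a rank two bundle $G$ on a curve or orbifold curve, let
\[
\gap(G) = \max \{ 2\deg A - \deg G : A \subset G \mbox{ a line subbundle} \}.
\]
Thus $G$ is semistable when $\gap(G) \leq 0$. The next lemma uses elementary modifications, as in Langton's theorem \cite{Lan75}. Bundles on orbifold curves are equivalent to parabolic bundles, whose appearance at the nodes of a degeneration is well known; see, for instance, \cite{BH21}.

\begin{lemma} \label{Lem:Model}
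The bundle $E$ extends to a vector bundle $\cE$ on $\cX$ such that $\gap(\cE|_{\cY_i}) \leq 1/e$ for all $i$, and $\gap(\cE|_{\cY_i}) \leq 0$ whenever $p_i$ is scalar.
\end{lemma}

\begin{proof}
Extensions exist, since the double dual of a coherent extension is locally free. For an extension $\cE$, let $\Delta(\cE) = 4c_2(\cE) - c_1(\cE)^2$. Fix a generically finite surjection $\pi$ from a smooth projective surface to $\cX$. Then $\Delta(\pi^*\cE) = \deg(\pi) \Delta(\cE)$ is an integer.

If this integer were negative, Bogomolov's theorem \cite{Bog78} would give an invertible subsheaf $A \subset \pi^*\cE$ such that $2c_1(A) - c_1(\pi^*\cE)$ has positive square and positive degree on an ample class. By the Hodge index theorem, this class would have positive degree on a component of a general fiber over $S$. That is impossible, since semistability is preserved by finite covers of curves in characteristic zero. So $\Delta$ attains a minimum. Among the extensions that minimize it, choose $\cE$ to minimize the sum of the indices $i$ for which $q_i$ is not scalar.

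Let $0 \to A \to \cE|_{\cY_i} \to B \to 0$ realize the gap $\epsilon = \deg A - \deg B$, which lies in $\frac1e \ZZ$. Let $\cE'$ be the kernel of $\cE \to B$. It is a vector bundle with $c_1(\cE') = c_1(\cE) - \cY_i$ and $c_2(\cE') = c_2(\cE) - \deg A$, so
\[
\Delta(\cE') = \Delta(\cE) - 2\epsilon - \cY_i^2.
\]
Minimality gives $\epsilon \leq 1/e$, and $\epsilon \leq 0$ if $i$ is $1$ or $g$.

Suppose that $1 < i < g$, that $\epsilon = 1/e$, and that $p_i$ is scalar. Then $\cE'$ also minimizes $\Delta$. The line bundle $A \otimes B^{-1}$ has degree $1/e$ and trivial character at $p_i$. Its character at $q_i$ is therefore that of the reduced orbifold point $q_i$. This character is nontrivial, and it is also the character of $\cO(-\cY_i)|_{\cY_i}$ at $q_i$. So $q_i$ is not scalar for $\cE$, but the exact sequence
\[
0 \to B(-\cY_i) \to \cE'|_{\cY_i} \to A \to 0
\]
shows that it is scalar for $\cE'$. The only other node affected is $q_{i-1}$. The sum of indices has decreased, a contradiction.
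\end{proof}

Fix such an extension. Let $H_i$ and $H'_i$ be the spaces attached to $\cE|_{\cY_i}$ in Section~\ref{Sec:Symbols}. Given $m$ and $m'$ such that $\gr^m_{p_i} H_i$ and $\gr^{m'}_{q_i} H_i$ are nonzero, the local sections with order at least $m$ at $p_i$ and at least $m'$ at $q_i$ form an ordinary vector bundle on $Y_i$. We call these the \emph{coarse bundles} on $Y_i$.

The determinant of a coarse bundle agrees with $L_i$ away from $p_i$ and $q_i$. Its triple \eqref{Eq:Triple} is therefore defined over $F_i$ and generic over $F_{i+1}$. If $p_i$ or $q_i$ is not scalar, then there are coarse bundles of both even and odd degree.

\begin{lemma} \label{Lem:Coarse}
Every coarse bundle of even degree is semistable. If $p_i$ is scalar, then every coarse bundle on $Y_i$ is semistable.
\end{lemma}

\begin{proof}
Let $G$ be a coarse bundle. After twisting $\cE|_{\cY_i}$ by a line bundle, we may assume $m = m' = 0$. The pullback of $G$ is then a subsheaf of $\cE|_{\cY_i}$. The determinant of the inclusion does not vanish at a scalar point, and vanishes to order at most $e-1$ at a nonscalar point. If $j$ of the points $p_i, q_i$ are nonscalar, it follows that
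\[
\gap(G) \leq \gap(\cE|_{\cY_i}) + j(1 - 1/e).
\]
By Lemma~\ref{Lem:Model}, this is less than $2$, and it is less than $1$ if $p_i$ is scalar. Finally, $\gap(G)$ is an integer with the same parity as $\deg G$.
\end{proof}

\begin{remark} \label{Rmk:Coarse}
The filtrations of $H_i$ defined by a coarse bundle $G$ are coarsenings of those defined by $\cE$. So a tensor that is admissible for $\cE|_{\cY_i}$ is admissible for $G$. At a scalar point, the two symbols agree up to indexing. At a nonscalar point, the finer filtration determines a line in the fiber of $G$. Every entry of the symbol for $G$ preserves this line, so every nonzero entry has this direction.
\end{remark}

\subsection{Patching the limits of the tensor}

The inequality in the next lemma is a rank two version of those used in \cite{EH83} and in the patching construction of \cite{JP14}. We also need the case of equality.

\begin{lemma} \label{Lem:Patching}
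There are nonzero tensors $\kappa_i \in H_i \otimes H'_i$, with scalar products, such that
\begin{enumerate}
\item $o_{p_1}(\kappa_1) > 0$ and $o_{q_g}(\kappa_g) > 0$,
\item $o_{q_i}(\kappa_i) + o_{p_{i+1}}(\kappa_{i+1}) \geq 0$ for $1 \leq i < g$, and
\item if both orders in \textup{(2)} are zero, then $\sigma_{q_i}(\kappa_i)$ and $\sigma_{p_{i+1}}(\kappa_{i+1})$ agree, up to reindexing and a nonzero factor.
\end{enumerate}
\end{lemma}

\begin{proof}
Change base to $\CC[[t]]$. The tensor $\kappa$ lies in $W \otimes W'$, where
\[
W = H^0(E(Rp+Rq)) \quad \mbox{and} \quad W' = H^0(K \otimes E^*(Rp+Rq))
\]
are vector spaces over $\CC((t))$. Extend $K$ by the relative dualizing sheaf. The sections that are regular at the generic point of $\cY_i$ form lattices $W_i$ and $W'_i$, whose reductions modulo $t$ inject into $H_i$ and $H'_i$. Let $r_i$ be the largest integer with $\kappa \in t^{r_i} W_i \otimes W'_i$, and let $\kappa_i$ be the reduction of $t^{-r_i}\kappa$. It is nonzero, and its product is scalar. In the expansions of $\kappa$ along the sections $p$ and $q$, only terms with $m + m' \geq 1$ occur. This proves (1).

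At the node $q_i$, suppose $\cY_i$ is given by $\eta = 0$. Choose an equivariant frame of $\cE$, and substitute $\eta = t/\xi$ to write
\[
\kappa = \sum c_{m,m'}(t) \; \xi^m \otimes \xi^{m'} \frac{d\xi}{\xi}
= - \sum t^{m+m'} c_{m,m'}(t) \; \eta^{-m} \otimes \eta^{-m'} \frac{d\eta}{\eta}.
\]
For all $m$ and $m'$, we have
\[
\ord_t c_{m,m'} \geq r_i \quad \mbox{and} \quad \ord_t c_{m,m'} + m + m' \geq r_{i+1}.
\]
The expansion of $\kappa_i$ at $q_i$ is the coefficient of $t^{r_i}$ in the first sum, and that of $\kappa_{i+1}$ at $p_{i+1}$ is the coefficient of $t^{r_{i+1}}$ in the second. Taking a term that computes each order, we find
\[
r_{i+1} \leq r_i + o_{q_i}(\kappa_i) \quad \mbox{and} \quad r_i \leq r_{i+1} + o_{p_{i+1}}(\kappa_{i+1}).
\]
This proves (2). If both orders vanish, then $r_i = r_{i+1}$, and both symbols are proportional to the family of coefficients of $t^{r_i}$ in the $c_{m,-m}(t)$.
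\end{proof}

\section{Proof of Theorem~\ref{Thm:Pointed}} \label{Sec:Proof}

We keep the notation of Section~\ref{Sec:Chain}, and show that the tensors $\kappa_i$ cannot exist.

\begin{proof}[Proof of Theorem~\ref{Thm:Pointed}]
Let $j$ be the smallest index with $o_{q_j}(\kappa_j) > 0$, and let $i \leq j$ be the largest index with $o_{p_i}(\kappa_i) > 0$. For $i \leq l < j$, the orders $o_{q_l}(\kappa_l)$ and $o_{p_{l+1}}(\kappa_{l+1})$ are both nonpositive. By Lemma~\ref{Lem:Patching} they are both zero, and the two symbols at this node are nonzero and proportional.

Since $\sigma_{p_i}(\kappa_i) = 0$, Lemma~\ref{Lem:Symbols} shows inductively that $\kappa_i, \ldots, \kappa_j$ are admissible. It also shows that the nodes $q_i, \ldots, q_{j-1}$ are scalar, because the symbols there are nonzero.

Suppose first that $i = j$. If $p_i$ and $q_i$ are both scalar, then any coarse bundle on $Y_i$ is semistable and both symbols vanish, contradicting Lemma~\ref{Lem:Vanishing}. Otherwise, choose a coarse bundle $G$ of degree zero, which is semistable by Lemma~\ref{Lem:Coarse}. If exactly one of the two points is scalar, then the symbol for $G$ vanishes there. The other symbol vanishes by Lemmas~\ref{Lem:Even}(1) and \ref{Lem:Roots}, and we have the same contradiction. If neither point is scalar, then Lemma~\ref{Lem:Even}(2) applies to the two lines in Remark~\ref{Rmk:Coarse}. The unstable bundle it produces is another coarse bundle of degree zero, contradicting Lemma~\ref{Lem:Coarse}.

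Now suppose that $i < j$. We claim that, for $i \leq l < j$,
\[
\sigma_{q_l}(\kappa_l) \mbox{ is tropically balanced over } F_{l+1}.
\]
Choose a coarse bundle $G$ on $Y_l$, of even degree if possible. If this is not possible, then $p_l$ is scalar, so $G$ is semistable in either case. If $\deg G$ is odd, the claim follows from Lemma~\ref{Lem:Odd}. Suppose $\deg G$ is even. The symbol of $\kappa_l$ at $p_l$ with respect to $G$ is tropically balanced over $F_l$. For $l > i$, this holds by induction and Lemma~\ref{Lem:Patching}(3). For $l = i$, it holds because the symbol is zero or has a single class. The claim now follows from Lemma~\ref{Lem:Even}(1) and Proposition~\ref{Prop:Transfer}.

Thus $\sigma_{p_j}(\kappa_j)$ is nonzero and tropically balanced over $F_j$. Since $p_j$ is scalar, all coarse bundles on $Y_j$ are semistable. By Lemma~\ref{Lem:Odd}, none of them has odd degree. Hence $q_j$ is scalar, and the symbol of $\kappa_j$ at $q_j$ is zero with respect to any coarse bundle. But then Lemmas~\ref{Lem:Even}(1) and \ref{Lem:Roots} give $\sigma_{p_j}(\kappa_j) = 0$, a contradiction.
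\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Local}]
The deduction is standard; compare \cite[Chapter~IV]{ACGH} and \cite{Bud23}. On an \'etale neighborhood of $E$ in the smooth moduli space of stable bundles with determinant $L$, the cohomology of a universal bundle is computed by an $h^1(E) \times h^0(E)$ matrix of functions that vanish at $E$. The derivative of this matrix at $E$ is dual to $\mu_E$. By Theorem~\ref{Thm:Main}, the resulting morphism to the space of matrices is smooth at $E$.

The scheme $B^k(L)$ is the preimage of the variety of matrices with kernel of dimension at least $k$. The scheme of pairs $(E,V)$ is the pullback of the smooth variety of pairs consisting of a matrix and a $k$-dimensional subspace of its kernel. All assertions follow from the corresponding properties of generic determinantal varieties.
\end{proof}

\begin{thebibliography}{ABBR15}

\bibitem[ABBR15]{ABBR15}
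O.~Amini, M.~Baker, E.~Brugall\'e, and J.~Rabinoff.
\newblock Lifting harmonic morphisms {I}: metrized complexes and {B}erkovich skeleta.
\newblock {\em Res. Math. Sci.}, 2:Art.~7, 2015.

\bibitem[ACGH85]{ACGH}
E.~Arbarello, M.~Cornalba, P.~Griffiths, and J.~Harris.
\newblock {\em Geometry of algebraic curves, {V}ol.~{I}}.
\newblock Springer, 1985.

\bibitem[Ati57]{Ati57}
M.~Atiyah.
\newblock Vector bundles over an elliptic curve.
\newblock {\em Proc. London Math. Soc. (3)}, 7:414--452, 1957.

\bibitem[AV02]{AV02}
D.~Abramovich and A.~Vistoli.
\newblock Compactifying the space of stable maps.
\newblock {\em J. Amer. Math. Soc.}, 15:27--75, 2002.

\bibitem[BF98]{BF98}
A.~Bertram and B.~Feinberg.
\newblock On stable rank two bundles with canonical determinant and many sections.
\newblock In {\em Algebraic geometry}, pages 259--269. Marcel Dekker, 1998.

\bibitem[BH21]{BH21}
I.~Biswas and J.~Hurtubise.
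\newblock Degenerations of bundle moduli.
\newblock arXiv:2109.13358, 2021.

\bibitem[Bog78]{Bog78}
F.~Bogomolov.
\newblock Holomorphic tensors and vector bundles on projective manifolds.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 42:1227--1287, 1978.

\bibitem[Bud23]{Bud23}
N.~Budur.
\newblock Local structure of theta divisors and related loci of generic curves.
\newblock arXiv:2311.09250, 2023.

\bibitem[CLT12]{CLT12}
A.~Castorena, A.~L\'opez Mart\'in, and M.~Teixidor i Bigas.
\newblock Petri map for vector bundles near good bundles.
\newblock arXiv:1203.0983, 2012.

\bibitem[COP19]{COP19}
M.~Chan, B.~Osserman, and N.~Pflueger.
\newblock The {G}ieseker-{P}etri theorem and imposed ramification.
\newblock {\em Bull. Lond. Math. Soc.}, 51:945--960, 2019.

\bibitem[EH83]{EH83}
D.~Eisenbud and J.~Harris.
\newblock A simpler proof of the {G}ieseker-{P}etri theorem on special divisors.
\newblock {\em Invent. Math.}, 74:269--280, 1983.

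\bibitem[Gie82]{Gie82}
D.~Gieseker.
\newblock Stable curves and special divisors: {P}etri's conjecture.
\newblock {\em Invent. Math.}, 66:251--275, 1982.

\bibitem[GT09]{GT09}
I.~Grzegorczyk and M.~Teixidor i Bigas.
\newblock Brill-{N}oether theory for stable vector bundles.
\newblock In {\em Moduli spaces and vector bundles}, London Math. Soc. Lecture Note Ser. 359, pages 29--50. Cambridge Univ. Press, 2009.

\bibitem[JP14]{JP14}
D.~Jensen and S.~Payne.
\newblock Tropical independence {I}: {S}hapes of divisors and a proof of the {G}ieseker-{P}etri theorem.
\newblock {\em Algebra Number Theory}, 8:2043--2066, 2014.

\bibitem[Lan75]{Lan75}
S.~Langton.
\newblock Valuative criteria for families of vector bundles on algebraic varieties.
\newblock {\em Ann. of Math. (2)}, 101:88--110, 1975.

\bibitem[Muk01]{Muk01}
S.~Mukai.
\newblock Non-abelian {B}rill-{N}oether theory and {F}ano 3-folds.
\newblock {\em Sugaku Expositions}, 14:125--153, 2001.

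\bibitem[Oss13]{Oss13}
B.~Osserman.
\newblock Brill-{N}oether loci with fixed determinant in rank 2.
\newblock {\em Internat. J. Math.}, 24, 2013. arXiv:1005.0448.

\bibitem[Sil94]{Sil94}
J.~Silverman.
\newblock {\em Advanced topics in the arithmetic of elliptic curves}.
\newblock Springer, 1994.

\bibitem[Tei08]{Tei08}
M.~Teixidor i Bigas.
\newblock Petri map for rank two bundles with canonical determinant.
\newblock {\em Compos. Math.}, 144:705--720, 2008.

\bibitem[Tei10]{Tei10}
M.~Teixidor i Bigas.
\newblock Existence of vector bundles of rank two with fixed determinant and sections.
\newblock arXiv:1007.2308, 2010.

\bibitem[Vis89]{Vis89}
A.~Vistoli.
\newblock Intersection theory on algebraic stacks and on their moduli spaces.
\newblock {\em Invent. Math.}, 97:613--670, 1989.

\bibitem[Wel85]{Wel85}
G.~Welters.
\newblock A theorem of {G}ieseker-{P}etri type for {P}rym varieties.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 18:671--683, 1985.

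\end{thebibliography}

\end{document}
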